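\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{R}}
\newcommand{\df}{\delta_f}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\title{On the splitting of Ricci shrinkers near generalized cylinders}
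\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Ricci shrinker close to $N\times\R^d$ in the pointed Gromov--Hausdorff topology splits off $\R^d$, provided that an explicit quadratic form on finitely many eigentensors of the shrinker $N$ is positive. The factor $N$ need not be Einstein, compact, stable or rigid. The condition holds for all Einstein shrinkers and all K\"ahler--Ricci shrinker surfaces. For compact $N$ we also treat finite quotients and forms of either sign. The proof rests on an exact identity for eigenfunctions of the drift Laplacian and requires no choice of gauge. As applications, we show that the cylinders over the Koiso--Cao and Feldman--Ilmanen--Knopf surfaces are rigid, and we obtain an explicit gap above the eigenvalue $1/2$.
\end{abstract}

\tableofcontents

\section{Introduction}

A Ricci shrinker $(M^m,g,f)$ consists of a complete connected Riemannian manifold and a smooth function satisfying
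\begin{equation}\label{eq:sol}
\Rc+\na^2f=\frac12g,\qquad \Sc+|\na f|^2=f.
\end{equation}
These self-similar solutions model the finite-time singularities of the Ricci flow, and they are not classified in any dimension above three. Following \cite{LLW21}, we mark each shrinker at a minimum point of $f$ and give the set $\MM_m$ of all $m$-dimensional shrinkers the pointed Gromov--Hausdorff topology. A shrinker is \emph{rigid} if all sufficiently close shrinkers are isometric to it.

The rigidity of the Gaussian shrinker $(\R^d,g_E,|z|^2/4)$ is due to Yokota \cite{Yo12} and Li--Wang \cite{LW20}. That of round cylinders was proved by Li--Wang \cite{LW24} for $S^{m-1}\times\R$ and by Colding--Minicozzi \cite{CM25} in general; Bamler--Lai \cite{BL26} gave another proof. Li--Zhang \cite{LZ23} proved that $N\times\R^d$ and its finite quotients are rigid when $N$ is an $H$-stable Einstein manifold with an obstruction of order $3$. Fang--Li \cite{FL26} recently reached the same conclusion for every compact Einstein manifold $N$ that is rigid as a shrinker, and Li \cite{Li26} developed their method into a \L{}ojasiewicz inequality for an arbitrary compact Einstein factor. In another direction, Li--Yan--Zhang \cite{LYZ26} and Kim--Ozuch \cite{KO26} proved the rigidity of the four-dimensional Feldman--Ilmanen--Knopf (FIK) shrinker, using the linear stability established by Naff--Ozuch \cite{NO25a}.

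In all of the results on cylinders, the cross-section is compact and Einstein. We remove both restrictions for a large class of cross-sections, and we separate the problem from the rigidity of $N$ by proving that nearby shrinkers split. Write $\Delta_f=\Delta-\na_{\na f}$, and let $\LL h=\Delta_fh+2R_{ikjl}h_{kl}$ be the stability operator on symmetric $2$-tensors. Throughout the paper, integrals and $L^2$-spaces refer to the measure $e^{-f}\mathrm dV_g$.

\begin{defn}\label{def:Q}
Let $(N^n,g,f)$ be a Ricci shrinker with bounded curvature. For each integer $k\ge1$, set
\[
E_k=\Big\{h\in L^2(S^2N)\ \Big|\ \LL h=\frac k2h\Big\},\qquad Q_k(h)=\int_N\Big(f-\frac n2+k\Big)|h|^2.
\]
We call $N$ \emph{$Q$-positive} (resp.\ \emph{$Q$-negative}) if $Q_k$ is positive (resp.\ negative) definite on $E_k$ for every $k\ge1$.
\end{defn}

The spaces $E_k$ are finite-dimensional and vanish for large $k$. Our main result is the following.

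\begin{thm}[Main Theorem]\label{thm:main}
Let $N^n$ be a Ricci shrinker with bounded curvature, and let $d\ge1$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Suppose $N$ is $Q$-positive. For every neighborhood $\mathcal V$ of $N$ in $\MM_n$, each Ricci shrinker in $\MM_{n+d}$ sufficiently close to $N\times\R^d$ is isometric to $N'\times\R^d$ for some $N'\in\mathcal V$. In particular, $N\times\R^d$ is rigid if and only if $N$ is rigid.
\item Suppose $N$ is compact and either $Q$-positive or $Q$-negative. Let $\Gamma$ be a finite group of potential-preserving isometries acting freely on $N\times\R^d$. For every $\mathcal V$ as above, each Ricci shrinker in $\MM_{n+d}$ sufficiently close to $(N\times\R^d)/\Gamma$ is the quotient of $N'\times\R^d$, for some $N'\in\mathcal V$, by a free action of $\Gamma$. If $N$ is rigid, then so is $(N\times\R^d)/\Gamma$.
\end{enumerate}
\end{thm}

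The next theorem verifies the hypothesis in several settings.

\begin{thm}\label{thm:classes}
A Ricci shrinker $(N^n,g,f)$ with bounded curvature is $Q$-positive in each of the following cases:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $f\ge n/2-1$; this includes every Einstein shrinker;
\item $n=4$ and $E_1=0$;
\item $n=4$ and $N$ is K\"ahler, whether compact or not.
\end{enumerate}
If $\Rc$ spans $\bigoplus_kE_k$, as it does when $N$ is compact and linearly stable, then $N$ is $Q$-positive or $Q$-negative unless $\int_N\big(n-(f-n/2)^3\big)=0$.
\end{thm}

Case (i) and Theorem \ref{thm:main}(b) contain the cylinder theorems of \cite{LW24,CM25,LZ23,FL26}. By case (iii), splitting holds with no further hypothesis near the product of $\R^d$ with any K\"ahler--Ricci shrinker surface. We also prove that the Koiso--Cao shrinker on $\CP^2\#\overline{\CP^2}$ is rigid (Theorem \ref{thm:KC}). This gives what appear to be the first rigid cylinders with a non-Einstein cross-section.

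\begin{cor}\label{cor:ex}
For every $d\ge1$, the product of the four-dimensional Koiso--Cao shrinker with $\R^d$ is rigid, and so are its finite smooth quotients. The product of the four-dimensional FIK shrinker with $\R^d$ is rigid.
\end{cor}

For a single Euclidean direction the argument is effective, and no model, curvature bound or entropy bound is needed.

\begin{thm}[Eigenvalue gap]\label{thm:gap}
Let $(M^m,g,f)$ be any Ricci shrinker and put $\theta=m/2-\min f$. Every eigenvalue $\lambda\in(1/2,1)$ of $-\Delta_f$ on functions satisfies
\begin{equation}\label{eq:gap}
\theta\ge2(1-\lambda)\left(1-\sqrt{m\Big(1-\frac1{2\lambda}\Big)}\right).
\end{equation}
In particular, $M$ splits off a line if $\theta<1$ and the first nonzero eigenvalue satisfies
\[
\lambda_1<\frac12+\frac{(1-\theta)^2}{2(1+\sqrt m)^2}.
\]
\end{thm}

For Einstein manifolds, $\theta=0$ and \eqref{eq:gap} is the sharp Lichnerowicz estimate. For the product of an Einstein manifold with a line, $\theta=1/2$. Thus the criterion applies near all such cylinders, with constants that depend only on the dimension. The gap theorems in \cite{LZZ24} and \cite[Section 5]{LZ23} concern the case in which at least $m-3$ eigenvalues are close to $1/2$.

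The proof of Theorem \ref{thm:main} has three parts.

(I) An identity for eigenfunctions.

The function $w=f-m/2$ satisfies $\Delta_fw=-w$ on every shrinker. If $\Delta_fu=-\lambda u$ and $\int u^2=1$, then testing the Bochner formula against $1$ and $w$ gives
\[
\int|\na^2u|^2=\Big(\lambda-\frac12\Big)\lambda,\qquad \int w|\na^2u|^2=\Big(\lambda-\frac12\Big)(\lambda-1)\int wu^2 .
\]
The small factor $\lambda-1/2$ cancels in the quotient. Hence, if $u$ is close to a linear function and $\na^2u\neq0$, the mean of $w$ with respect to $|\na^2u|^2$ is close to $-1$.

(II) The limit of the normalized Hessians.

Along a sequence converging to $N\times\R^d$, the same identity prevents $\na^2u/\|\na^2u\|$ from escaping to infinity. The limit is a nonzero element of $E_1(N\times\R^d)$ on which $Q_1\le0$. A Hermite expansion shows that this is impossible if $N$ is $Q$-positive, so $\na^2u=0$. When $N$ is Einstein, $Q_k(h)=k\|h\|^2$, and this positivity corresponds to the radial obstruction found by Fang--Li \cite{FL26}. The form $Q$ extends their obstruction to general shrinkers. What is different here is that it arises from an exact identity on the nearby shrinker, so that no slice, Taylor expansion or finite-dimensional reduction is needed.

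(III) One extension step.

Near a quotient, the covering is initially defined only on a large compact set. We apply (I) and (II) to Dirichlet eigenfunctions on the largest sublevel set of $f$ with controlled curvature, and use pseudolocality to show that this set is the whole manifold. The use of almost parallel gradients together with pseudolocality is taken from the extension arguments of \cite{CM25,LZ23}.

We do not prove splitting for an arbitrary factor $N$. Example \ref{ex:indef} exhibits a compact shrinker of dimension $12$ on which $Q_2$ is indefinite, and we do not know whether splitting holds there.

The paper is arranged as follows. Section 2 establishes the identity in (I) and proves Theorem \ref{thm:gap}. Section 3 contains the elementary properties of $Q$. Theorem \ref{thm:main} is proved in Section 4. Section 5 treats K\"ahler surfaces and completes the proof of Theorem \ref{thm:classes}. Section 6 proves the rigidity of the Koiso--Cao shrinker and Corollary \ref{cor:ex}, and Section 7 gives the indefinite example.

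\section{Eigenfunctions on Ricci shrinkers}

On any shrinker, $w$ denotes $f$ minus half the dimension, $p$ is a minimum point of $f$, and $\df=\operatorname{div}-\iota_{\na f}$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the weighted $L^2$ product and norm. We recall that $\Sc\ge0$ \cite{Ch09}, with strict inequality unless the shrinker is Gaussian. Moreover,
\begin{equation}\label{eq:basic}
\Delta_fw=-w,\qquad |\na f|^2\le f,\qquad f\ge\frac14\big(d(p,\cdot)-5m\big)_+^2,
\end{equation}
where the last estimate is from \cite{CZ10,HM11}. The spectrum of $-\Delta_f$ on functions is discrete, its nonzero eigenvalues are at least $1/2$, and eigenfunctions with eigenvalue $1/2$ have parallel gradients \cite{ChZ17}. We also use the commutation formulas \cite[Section 2]{CM25}
\begin{equation}\label{eq:comm}
\LL\na^2u=\na^2(\Delta_fu+u),\qquad \df\LL h=\Big(\Delta_f+\frac12\Big)\df h,\qquad \LL\,\Rc=\Rc .
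\end{equation}

It is convenient to treat complete shrinkers and their sublevel sets together.

\begin{defn}
A \emph{shrinker domain of height $L\in[4,\infty]$} is a connected finite Riemannian cover $\Omega$ of a component of $\{f<L\}$ in a Ricci shrinker, where $f$ has no critical point on the boundary of that component. Eigenfunctions on $\Omega$ are taken in the closure $H^1_0$ of the compactly supported functions.
\end{defn}

A domain of infinite height is a Ricci shrinker. Fix a smooth function $\zeta:\R\to[0,1]$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. For finite $\ell\in[4,L]$, the function $\zeta_\ell=\zeta(f-\ell)$ has compact support in $\Omega$, and \eqref{eq:basic} gives $|\na\zeta_\ell|^2+|\Delta_f\zeta_\ell|\le C\ell$. If $L=\infty$, we set $\zeta_L=1$ and $e^{-sL}=0$ for $s>0$.

For a compactly supported tensor $v$, we have $\int\la\na f,\na|v|^2\ra=\int w|v|^2$. Expanding $\int|\na v-\frac12\mathrm df\otimes v|^2\ge0$ and using $|\na f|^2\le f$, we obtain
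\begin{equation}\label{eq:hardy}
\int(f-m)|v|^2\le4\int|\na v|^2 .
\end{equation}
This extends to $H_0^1$. If $\Delta_fu=-\lambda u$, we have the pointwise formulas
\begin{equation}\label{eq:boch}
\frac12\Delta_fu^2=|\na u|^2-\lambda u^2,\qquad \frac12\Delta_f|\na u|^2=|\na^2u|^2-\Big(\lambda-\frac12\Big)|\na u|^2 .
\end{equation}

\begin{lem}\label{lem:agmon}
Let $u$ be an eigenfunction on an $m$-dimensional shrinker domain of height $L$, with $\lambda\le1$ and $\|u\|=1$. For each $s\in(0,1)$ there is $C=C(m,s)$ such that
\begin{equation}\label{eq:agmon}
\int e^{sf}\big(u^2+|\na u|^2\big)\le C,\qquad \int_{\{\ell-2\le f\le\ell-1\}}|\na^2u|^2\le Ce^{-s\ell}
\end{equation}
for all finite $\ell\in[4,L]$.
\end{lem}

\begin{proof}
Let $\phi=e^{s\min\{f,j\}/2}$. Then $\phi u\in H_0^1$, and
\[
\int|\na(\phi u)|^2=\int(\lambda\phi^2+|\na\phi|^2)u^2\le\int\Big(1+\frac{s^2f}4\Big)\phi^2u^2 .
\]
By \eqref{eq:hardy}, $(1-s^2)\int f\phi^2u^2\le(m+4)\int\phi^2u^2$. Splitting the last integral at $f=2(m+4)/(1-s^2)$ gives $\int(1+f)\phi^2u^2\le C$. The displayed inequality then bounds $\int\phi^2|\na u|^2$, and the first estimate follows as $j\to\infty$.

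For the second, integrate the second formula in \eqref{eq:boch} against a cutoff function of $f$ supported in $\{\ell-3<f<\ell\}$. The integral in question is at most $C\ell\int_{\{f\ge\ell-3\}}|\na u|^2$, and we apply the first estimate with an exponent in $(s,1)$.
\end{proof}

The following identities are the basis of the paper.

\begin{prop}\label{prop:id}
In the setting of Lemma \ref{lem:agmon},
\begin{align}
\int\zeta_L^2|\na^2u|^2&=\Big(\lambda-\frac12\Big)\lambda+O(e^{-sL}),\label{eq:id0}\\
\int\zeta_L^2w|\na^2u|^2&=\Big(\lambda-\frac12\Big)(\lambda-1)\int wu^2+O(e^{-sL}),\label{eq:id1}
\end{align}
where the implicit constants depend only on $m$ and $s$.
\end{prop}

\begin{proof}
Let $(\phi,\mu)$ be $(1,0)$ or $(w,1)$, so that $\Delta_f\phi=-\mu\phi$. The function $\Delta_f(\zeta_\ell^2\phi)+\mu\zeta_\ell^2\phi$ is supported in $\{\ell-2\le f\le\ell-1\}$ and bounded by $C\ell^2$. Integrate \eqref{eq:boch} against $\zeta_\ell^2\phi$, and estimate the errors by Lemma \ref{lem:agmon} with an exponent in $(s,1)$. This gives
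\begin{align*}
\int\zeta_\ell^2\phi|\na u|^2&=\Big(\lambda-\frac\mu2\Big)\int\phi u^2+O(e^{-s\ell}),\\
\int\zeta_\ell^2\phi|\na^2u|^2&=\Big(\lambda-\frac12-\frac\mu2\Big)\int\zeta_\ell^2\phi|\na u|^2+O(e^{-s\ell}).
\end{align*}
Take $\ell=L$ if $L$ is finite. Otherwise let $\ell\to\infty$, using Fatou's lemma and $f\ge0$ to see that $(1+f)|\na^2u|^2$ is integrable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Put $\ep=\lambda-1/2>0$ and $B=\int wu^2$, where $u$ is a unit eigenfunction. Since $w\ge-\theta$, Proposition \ref{prop:id} gives $-\theta\ep\lambda\le\ep(\lambda-1)B$, that is, $\theta\lambda\ge(1-\lambda)B$. On the other hand,
\[
\int u\Delta u=-\lambda+\frac12\int\la\na f,\na u^2\ra=-\lambda+\frac B2,\qquad \Big|\int u\Delta u\Big|\le\sqrt m\,\|\na^2u\|=\sqrt{m\ep\lambda}.
\]
Thus $B\ge2\lambda-2\sqrt{m\ep\lambda}$, which proves \eqref{eq:gap}.

Since $\ep/\lambda\le2\ep<1$, it follows that $1-\theta\le2\ep+\sqrt{2m\ep}\le(1+\sqrt m)\sqrt{2\ep}$. Under the final hypothesis of the theorem, this leaves only $\lambda_1=1/2$. The eigenfunction then has a parallel gradient, and $M$ splits.
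\end{proof}

\section{The quadratic form on generalized cylinders}

In this section $(N^n,g,f)$ has bounded curvature. By \cite[Section 3]{LZ23}, $\LL$ is self-adjoint, its spectrum is discrete and bounded above, and its $L^2$ eigentensors have all derivatives in $L^2$, even after multiplication by powers of $f$. This justifies the integrations by parts here and in Section 5.

\begin{lem}\label{lem:div}
If $h\in E_k$ and $k\ge1$, then $\df h=0$.
\end{lem}

\begin{proof}
By \eqref{eq:comm}, $v=\df h$ satisfies $\Delta_fv=\frac{k-1}2v$. Hence $\na v=0$, and $\|v\|^2=-(h,\na v)=0$.
\end{proof}

Let $\{P_I\}$ be the Hermite polynomials on $\R^d$, orthonormal for $e^{-|z|^2/4}\mathrm dz$ and indexed by multi-indices $I$. The drift Laplacian of $\R^d$ acts on $P_I$ by $-|I|/2$.

\begin{lem}\label{lem:prod}
Every $T\in E_k(N\times\R^d)$ is a finite sum $T=\sum_IP_I(z)T_I$ with $T_I\in E_{k+|I|}(N)$, and
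\[
Q_k(T)=\sum_IQ_{k+|I|}(T_I).
\]
Consequently, $N\times\R^d$ is $Q$-positive (resp.\ $Q$-negative) if and only if $N$ is.
\end{lem}

\begin{proof}
On components with at least one Euclidean index, $\LL$ acts as the nonpositive operator $\Delta_f$. These components of $T$ therefore vanish. Expanding the remaining component in Hermite polynomials gives the first assertion.

The function $w$ of the product is $w_N+w_E$, where $w_E=|z|^2/4-d/2$. Let $a_j=\sqrt2\,\pa_{z_j}$ be the lowering operators. Then $z_j=\sqrt2(a_j+a_j^*)$, so
\[
w_E=\sum_j\Big(a_j^*a_j+\frac12a_j^2+\frac12(a_j^*)^2\Big).
\]
Hence $(w_EP_I,P_{I'})=|I|\delta_{II'}$ when $|I|=|I'|$. When $|I|\ne|I'|$, the tensors $T_I$ and $T_{I'}$ lie in different eigenspaces and are orthogonal. It follows that
\[
\int(w_N+w_E+k)|T|^2=\sum_I\int_N(w_N+|I|+k)|T_I|^2 .
\]
The last assertion follows, since every element of $E_k(N)$ lifts to $E_k(N\times\R^d)$.
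\end{proof}

\begin{lem}\label{lem:point}
If $f\ge n/2-k$, then $Q_k$ is positive definite on $E_k$.
\end{lem}

\begin{proof}
The weight $w+k$ is nonnegative. It cannot vanish on an open set, because $\Delta_fw=-w$.
\end{proof}

\begin{lem}\label{lem:ric}
We have $\Rc\in E_2$ and $Q_2(\Rc)=\frac12\int(n-w^3)$.
\end{lem}

\begin{proof}
The first claim is part of \eqref{eq:comm}. Integrating $\Delta_f\Sc=\Sc-2|\Rc|^2$ against $1$ and $w$ gives $\int|\Rc|^2=\frac12\int\Sc$ and $\int w|\Rc|^2=\int w\Sc$. Hence $Q_2(\Rc)=\int(w+1)\Sc$. Now substitute $\Sc=w+n/2-|\na w|^2$ and use
\[
\int w=0,\qquad \int|\na w|^2=\int w^2,\qquad \int w|\na w|^2=\frac12\int w^3. \qedhere
\]
\end{proof}

Since $f\ge0$, Lemma \ref{lem:point} proves cases (i) and (ii) of Theorem \ref{thm:classes}. Lemma \ref{lem:ric} proves its last assertion. Here linear stability means that the multiples of $\Rc$ are the only divergence-free eigentensors of $\LL$ with positive eigenvalue, so it implies $\bigoplus_kE_k=\R\,\Rc$ by Lemma \ref{lem:div}.

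\section{Proof of the main theorem}

Put $m=n+d$ and $(\bar M,\bar g,\bar f)=(N\times\R^d,g_N\times g_E,f_N+|z|^2/4)$. We say that shrinker domains $(\Omega_i,g_i,f_i)$ of heights $L_i\to\infty$ \emph{converge} to a shrinker if there are comparison embeddings of an exhaustion of that shrinker into $\Omega_i$ with two properties. First, the pullbacks of $g_i$ and $f_i$ converge smoothly on compact sets. Second, for each $\ell$, the set $\{f_i\le\ell\}$ lies in the image of a fixed compact set for all large $i$.

If a sequence in $\MM_m$ converges to an element of $\MM_m$, then its entropies are bounded below and the convergence is smooth, by \cite[Proposition 5.8 and Theorem 1.1]{LLW21}; for $m\le3$ one uses the classification. By \eqref{eq:basic}, a subsequence therefore converges in the sense just defined. It suffices to prove the conclusions of Theorem \ref{thm:main} along a subsequence of any such sequence.

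By Lemma \ref{lem:prod}, we may move any Euclidean factor of $N$ into $\R^d$. We therefore assume from now on that $N$ does not split off a line.

\begin{prop}\label{prop:key}
Let $\Omega_i$ be shrinker domains of heights $L_i$ converging to $\bar M$. Let $u_{i,0},u_{i,1},\dots$ be orthonormal eigenfunctions on $\Omega_i$, with eigenvalues $\lambda_{i,0}<\lambda_{i,1}\le\cdots$. After passing to a subsequence and rotating $\R^d$, the following hold for $1\le j\le d$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\lambda_{i,j}\to1/2$, and $u_{i,j}\to c_0z_j$ smoothly on compact sets, for a constant $c_0>0$.
\item Suppose that $N$ is $Q$-positive, or that $N$ is $Q$-negative and the curvatures of the $\Omega_i$ are uniformly bounded. Then for each $s\in(0,1)$ there is a constant $C$ such that, for all large $i$,
\begin{equation}\label{eq:key}
\int\zeta_{L_i}^2|\na^2u_{i,j}|^2\le Ce^{-sL_i}.
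\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(i) Transplant cutoffs of $1,z_1,\dots,z_d$ to $\Omega_i$. The min--max principle gives $\lambda_{i,0}\to0$ and $\limsup\lambda_{i,d}\le1/2$. By elliptic estimates and Lemma \ref{lem:agmon}, the functions $u_{i,0},\dots,u_{i,d}$ subconverge to orthonormal eigenfunctions on $\bar M$ with eigenvalues at most $1/2$. The first limit is constant. The others are orthogonal to it, so they have eigenvalue $1/2$ and parallel gradients. Since $N$ contains no line factor, they are linear functions of $z$. Lemma \ref{lem:agmon} also gives
\begin{equation}\label{eq:B}
\int w_iu_{i,j}^2\longrightarrow\int_{\bar M}\bar w\,(c_0z_j)^2=1 .
\end{equation}

(ii) Fix $j$, omit it from the notation, and let $A_i$ be the left side of \eqref{eq:key}. If the assertion fails, then along a subsequence $A_i>0$ and $e^{-sL_i}/A_i\to0$. By \eqref{eq:id0}, $(\lambda_i-\frac12)/A_i\to2$. Set $T_i=A_i^{-1/2}\na^2u_i$. Then \eqref{eq:id1} and \eqref{eq:B} give
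\begin{equation}\label{eq:Ti}
\int\zeta_{L_i}^2|T_i|^2=1,\qquad \int\zeta_{L_i}^2f_i|T_i|^2\longrightarrow\frac m2-1 .
\end{equation}
By \eqref{eq:comm}, $\LL T_i=(1-\lambda_i)T_i$. Hence a subsequence converges smoothly on compact sets to a tensor $T$ on $\bar M$ with $\LL T=\frac12T$.

By \eqref{eq:Ti}, the integral of $\zeta_{L_i}^2|T_i|^2$ over $\{f_i>\ell\}$ is at most $m/\ell$ for large $i$. Thus $\|T\|=1$, and $T$ is a nonzero element of $E_1(\bar M)$. Since $f_i\ge0$, Fatou's lemma yields
\[
Q_1(T)=\int\Big(\bar f-\frac m2+1\Big)|T|^2\le0 .
\]
If $N$ is $Q$-positive, this contradicts Lemma \ref{lem:prod}.

Now suppose the curvatures are uniformly bounded, so that $|\Delta_{f_i}T_i|\le C|T_i|$. For $\phi=\zeta_\ell\sqrt{1+f_i}$, we have
\[
\int|\na(\phi T_i)|^2=\int|\na\phi|^2|T_i|^2-\phi^2\la\Delta_{f_i}T_i,T_i\ra\le\int(|\na\phi|^2+C\phi^2)|T_i|^2 .
\]
Combine this with \eqref{eq:hardy} and with the second estimate in \eqref{eq:agmon}, for an exponent in $(s,1)$. We obtain
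\[
\int\zeta_\ell^2f_i^2|T_i|^2\le C\int\zeta_\ell^2(1+f_i)|T_i|^2+CA_i^{-1}e^{-s\ell}.
\]
Taking $\ell=L_i$, or $\ell\to\infty$ if $L_i=\infty$, shows that $\int\zeta_{L_i}^2f_i^2|T_i|^2$ is bounded. The second integral in \eqref{eq:Ti} therefore passes to the limit without loss, and $Q_1(T)=0$. If $N$ is $Q$-negative, this again contradicts Lemma \ref{lem:prod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $M_i\to\bar M$, and apply Proposition \ref{prop:key} with $\Omega_i=M_i$ and $L_i=\infty$. For large $i$, the functions $u_{i,1},\dots,u_{i,d}$ have parallel and linearly independent gradients. Hence $M_i=N_i\times\R^d$, where $N_i$ is their common zero set. By \eqref{eq:sol}, $N_i$ is a shrinker and $f_i=f_{N_i}+|z|^2/4$. Since $u_{i,j}\to c_0z_j$, the shrinkers $N_i$ converge smoothly to $N$.

Thus $\bar M$ is rigid if $N$ is. The converse follows by taking products with $\R^d$ and using the uniqueness of the Euclidean de Rham factor.
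\end{proof}

For part (b) we use two results of Li--Wang \cite[Theorems 23 and 24]{LW20}. Consider $m$-dimensional shrinkers with entropy at least $-\mu_0$. The first result is noncollapsing: a ball of radius $r\le1$ on which $\Sc\le r^{-2}$ has volume at least $c(m,\mu_0)r^m$. The second is pseudolocality for the associated Ricci flow $(1-t)\psi_t^*g$, where $\psi_t$ is generated by $\na f/(1-t)$ and $\psi_0=\mathrm{Id}$. A curvature bound and noncollapsing make small balls almost Euclidean, so the two results combine to give the following statement. For each $K_0$ there is $\tau=\tau(m,\mu_0,K_0)\in(0,1/2)$ such that
\begin{equation}\label{eq:pseudo}
|\Rm|\le K_0\ \text{on }B(x,1)\quad\Longrightarrow\quad|\Rm|(\psi_t(x))\le\frac1t\ \text{ for }0<t\le\tau .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $(M_i,g_i,f_i,p_i)\to\bar M/\Gamma$, with entropies at least $-\mu_0$. Put $K_0=\max_N|\Rm|+1$, take $\tau$ from \eqref{eq:pseudo}, and let $K=\max\{K_0,1/\tau\}$. Fix $s\in(0,1)$ with $s^3>1-\tau$.

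\textbf{Step 1: the maximal domain and its cover.}
Let $M_i(\ell)$ be the component of $\{f_i<\ell\}$ containing $p_i$, and define
\[
L_i=\sup\{\ell\mid|\Rm|\le K\text{ on }M_i(\ell)\}.
\]
Smooth convergence gives $L_i\to\infty$. Choose $\ell_0>\max f_N$ so large that $|\Rm|\le K$ implies $\Sc\le\ell_0/2$. On the closure of $M_i(L_i)$, we then have $|\na f_i|^2\ge f_i/2$ wherever $f_i\ge\ell_0$. The gradient flow retracts $M_i(L_i)$ onto the core $\{f_i\le\ell_0\}$.

For large $i$, the comparison map identifies this core, up to isotopy, with $\{\bar f\le\ell_0\}/\Gamma$. The model covering therefore extends to a connected $\Gamma$-cover $\Omega_i\to M_i(L_i)$, and the comparison maps lift equivariantly. The $\Omega_i$ are shrinker domains of heights $L_i$ that converge to $\bar M$ and satisfy $|\Rm|\le K$. Proposition \ref{prop:key} applies to them.

We claim that $L_i=\infty$ for large $i$. Suppose instead that $L_i<\infty$ along a subsequence. In Steps 2--4 we omit the index $i$, and we call a quantity \emph{negligible} if it is bounded by $Ce^{-cL}$, with $C,c>0$ independent of $i$.

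\textbf{Step 2: almost parallel gradients.}
Let $D=\Omega\cap\{f<s^2L\}$, which is connected. On a ball of radius $L^{-1/2}$ centered in $D$, the oscillation of $f$ is bounded. By \eqref{eq:key}, the unweighted integral of $|\na^2u_j|^2$ over this ball is at most $Ce^{-(s-s^2)L}$. After the ball is rescaled to unit size, its curvature and $|\na f|$ are bounded above and its volume is bounded below. We apply interior estimates first to $\Delta_f\Rm=\Rm+\Rm*\Rm$ and then to $\LL\na^2u_j=(1-\lambda_j)\na^2u_j$. They show that $\na^2u_j$, $\na^3u_j$ and $\na^4u_j$ are negligible on $D$. By \eqref{eq:id0}, $\lambda_j-1/2$ is negligible as well.

Following $-\na f$, every point of $D$ is joined to the core by a path in $D$ of length at most $C\sqrt L$. Hence the functions $\la\na u_j,\na u_k\ra$ are constant on $D$ up to negligible errors. Apply to $U=(u_1,\dots,u_d)$ a constant matrix tending to $c_0^{-1}\mathrm{Id}$. We may then assume that $U\to z$ on compact sets, that $|U|\le C\sqrt L$ on $D$, and that
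\begin{equation}\label{eq:negl}
\la\na u_j,\na u_k\ra-\delta_{jk},\qquad \la\na u_j,\na f\ra-\frac{u_j}2,\qquad \la\na u_j,\na|\Rm|^2\ra
\end{equation}
are negligible on $D$. For the second quantity we used the eigenfunction equation. For the third, note that the Lie derivative of $g$ along $\na u_j$ is $2\na^2u_j$, so the derivative of $|\Rm|^2$ has the form $\Rm*\na^4u_j+\Rm*\Rm*\na^2u_j$.

\textbf{Step 3: improvement of the curvature bound.}
Let $V=-\sum_ju_j\na u_j$ and $\phi=f-|U|^2/4$. By \eqref{eq:negl}, $V\phi$ and $V|\Rm|^2$ are negligible on $D$. On $D\cap\{|U|\ge1\}$ we also have $Vf<0$ and $V|U|^2\le-|U|^2$. The integral curve of $V$ from any $x\in D$ thus stays in $D$ and reaches, in time at most $C\log L$, a point $y$ with
\[
|U(y)|\le1,\qquad \phi(y)=\phi(x)+o(1),\qquad |\Rm|^2(y)=|\Rm|^2(x)+o(1).
\]
Put $F=\max f_N$. If $\phi(y)\le F+3$, then $f(y)\le F+4$. In that case $y$ lies in the image of a fixed compact subset of $\bar M$, and smooth convergence gives $\phi(y)\le F+o(1)$.

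It follows that $\phi$ takes no value in $[F+1,F+2]$ on $D$. Since $D$ is connected, $\phi<F+1$ throughout $D$. All the endpoints $y$ therefore lie in the fixed compact region, and $|\Rm|\le K_0$ on $D$ for large $i$.

\textbf{Step 4: extension.}
If $x$ lies in the closure of $M(s^3L)$, then $B(x,1)\subset M(s^2L)$, so \eqref{eq:pseudo} applies at $x$. By \eqref{eq:sol},
\[
\frac{\mathrm d}{\mathrm dt}\big[(1-t)f(\psi_t(x))\big]=-\Sc(\psi_t(x)).
\]
In particular $f(\psi_t(x))\le2L$, and hence $\Sc(\psi_t(x))\le\min\{2L,C/t\}$ for $0<t\le\tau$. Integration gives
\[
(1-\tau)f(\psi_\tau(x))\ge f(x)-C\log L .
\]
By the choice of $s$, we have $f>L+1$ on the boundary of the open set $\psi_\tau(M(s^3L))$ for large $i$. This set contains the fixed point $p$, so it contains $M(L+1)$. On it, $|\Rm|\le1/\tau\le K$. This contradicts the definition of $L$ and proves the claim.

\textbf{Step 5: conclusion.}
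For large $i$, the cover $\Omega_i\to M_i$ is now a complete shrinker with $|\Rm|\le K$. As in part (a), Proposition \ref{prop:key} gives $\Omega_i=N_i\times\R^d$ with $N_i\to N$.

Suppose $N$ is rigid. Then we can identify $\Omega_i$ with $\bar M$, preserving the potential. The equivariant comparison maps subconverge to an element of the compact Lie group $G$ of potential-preserving isometries of $\bar M$. After conjugation by this element, the deck actions are homomorphisms $\Gamma\to G$ converging to the original inclusion. Since $\Gamma$ is finite, they are eventually conjugate to that inclusion \cite{We64}. Hence $M_i$ is isometric to $\bar M/\Gamma$.
\end{proof}

\section{K\"ahler--Ricci shrinker surfaces}

Let $(N^4,g,J,f)$ be a nonflat K\"ahler shrinker with bounded curvature. By Lemma \ref{lem:point}, only $Q_1$ has to be examined. The Weitzenb\"ock formulas below are of the type used by Hall--Murphy \cite{HaMu11} and Naff--Ozuch \cite{NO25b} in the study of linear stability.

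Write $\na f=Z+\bar Z$, where $Z$ is holomorphic of type $(1,0)$, and let $L_X$ denote the Lie derivative along $X$. Since $J\na f$ is a holomorphic Killing field preserving $f$, the operator
\[
\Lambda=L_{\bar Z}-L_Z=\sqrt{-1}\,L_{J\na f}
\]
on complex tensors is symmetric and commutes with $\LL$ and $\df$. We call its eigenvalues \emph{weights}. Both $\LL$ and $\Lambda$ preserve the types $(2,0)$, $(1,1)$ and $(0,2)$ of symmetric tensors. Components of different types or weights are orthogonal for the Hermitian extension of $Q_k$, so they can be treated separately. For a function $F$ and a nonzero tensor $T$, write $[F]_T=\|T\|^{-2}\int F|T|^2$.

\begin{lem}\label{lem:anti}
Let $\beta\ne0$ be a symmetric $L^2$ tensor of type $(0,2)$ and weight $\sigma$, with $\df\beta=0$ and $\LL\beta=\nu\beta$. Regard $\beta$ as a $(0,1)$-form with values in $T^{1,0}N$. Then either $\bp\beta=0$ and $\sigma=\nu$, or
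\[
\nu+1\le\sigma\le[2-\Sc]_\beta-\nu .
\]
\end{lem}

\begin{proof}
Assume $\|\beta\|=1$. We use a unitary frame, sum over repeated indices, and put $D_k=\na_k-f_k$ and $D_{\bar k}=\na_{\bar k}-f_{\bar k}$. Then $\Delta_f=D_k\na_{\bar k}+D_{\bar k}\na_k$, $D_k\beta_{\bar k\bar j}=0$, and
\begin{equation}\label{eq:weight}
\sigma\beta_{\bar i\bar j}=f_k\na_{\bar k}\beta_{\bar i\bar j}-f_{\bar k}\na_k\beta_{\bar i\bar j}+f_{k\bar i}\beta_{\bar k\bar j}+f_{k\bar j}\beta_{\bar i\bar k}.
\end{equation}
The Ricci identity and \eqref{eq:sol} give
\[
D_k\na_{\bar i}\beta_{\bar k\bar j}=\frac12\beta_{\bar i\bar j}-(\Rm\,\beta)_{\bar i\bar j},\qquad D_{\bar k}\na_k\beta=D_k\na_{\bar k}\beta+(\sigma-1)\beta .
\]
Let $\gamma_{\bar k\bar i\bar j}=\na_{\bar k}\beta_{\bar i\bar j}-\na_{\bar i}\beta_{\bar k\bar j}$ be the components of $\bp\beta$. The equation $\LL\beta=\nu\beta$ becomes
\begin{equation}\label{eq:gamma}
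2D_k\gamma_{\bar k\bar i\bar j}=(\nu-\sigma)\beta_{\bar i\bar j}.
\end{equation}
Pairing with $\beta$ gives $\|\gamma\|^2=\sigma-\nu$. This settles the case $\gamma=0$, so assume $\gamma\ne0$.

For the lower bound, let $v_{\bar j}=\gamma_{\bar1\bar2\bar j}$. This is a $(0,1)$-form with values in $\Lambda^{0,2}$, and $\|\gamma\|^2=2\|v\|^2$. It satisfies $[D_k,\na_{\bar l}]v_{\bar j}=R_{k\bar lq\bar j}v_{\bar q}+\frac12\delta_{kl}v_{\bar j}$. With $r=\int R_{q\bar j}v_{\bar q}\overline{v_{\bar j}}$, integration by parts yields
\begin{align*}
\sum_{k,j}\|D_kv_{\bar j}\|^2&=\sum_{k,j}\|\na_{\bar k}v_{\bar j}\|^2+r+\|v\|^2,\\
0\le\|D_jv_{\bar j}\|^2&=\int\na_{\bar k}v_{\bar j}\,\overline{\na_{\bar j}v_{\bar k}}+r+\frac12\|v\|^2 .
\end{align*}
Subtracting and using the Cauchy--Schwarz inequality, we get $\sum\|D_kv_{\bar j}\|^2\ge\frac12\|v\|^2$. The squared norm of \eqref{eq:gamma} is then
\[
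(\sigma-\nu)^2=4\sum_{k,j}\|D_kv_{\bar j}\|^2\ge\|\gamma\|^2=\sigma-\nu ,
\]
and hence $\sigma-\nu\ge1$.

For the upper bound, let $\rho_{\bar k\bar i\bar j}=f_{\bar k}\beta_{\bar i\bar j}-f_{\bar i}\beta_{\bar k\bar j}$, so that $|\rho|^2\le|\na f|^2|\beta|^2$. Integrating by parts with $\df\beta=0$, and then using \eqref{eq:weight}, we find
\[
\re(\gamma,\rho)=2\re\int\big(f_k\na_{\bar k}\beta_{\bar i\bar j}+f_{k\bar i}\beta_{\bar k\bar j}\big)\overline{\beta_{\bar i\bar j}}=\sigma+\re(\na_{\na f}\beta,\beta)=\sigma+\frac12[w]_\beta .
\]
Since $|\na f|^2-w=2-\Sc$, it follows that
\[
0\le\|\gamma-\rho\|^2\le(\sigma-\nu)-2\sigma+[2-\Sc]_\beta . \qedhere
\]
\end{proof}

For tensors of type $(1,1)$ we pass to differential forms. Let $\pa^*$ and $\bp^*$ be the \emph{weighted} adjoints, which differ from the usual ones by $\iota_Z$ and $\iota_{\bar Z}$. The Laplacians $\Box'=\pa\pa^*+\pa^*\pa$ and $\Box''=\bp\bp^*+\bp^*\bp$ are obtained from the usual Dolbeault Laplacian by adding $L_Z$ and $L_{\bar Z}$, respectively. Because $Z$ is holomorphic, $\pa\bp^*+\bp^*\pa=0$. Both Laplacians therefore commute with $\pa,\bp,\pa^*,\bp^*$, and $\Box''-\Box'=\Lambda$.

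If $h$ has type $(1,1)$ and $\eta=h(J\cdot,\cdot)$, then $\LL h$ corresponds to $\eta-(\Box'+\Box'')\eta$; see \cite{HaMu11}. Thus, if $h\neq0$ has weight $\sigma$ and $\LL h=\nu h$, then
\begin{equation}\label{eq:ab}
\Box'\eta=a\eta,\quad\Box''\eta=b\eta,\qquad a=\frac{1-\nu-\sigma}2\ge0,\quad b=\frac{1-\nu+\sigma}2\ge0 .
\end{equation}
The condition $\df h=0$ means $\pa^*\eta=\bp^*\eta=0$. It implies $\pa^*\bp\eta=0$ and
\begin{equation}\label{eq:ddbar}
\|\pa\bp\eta\|^2=a\|\bp\eta\|^2=ab\|\eta\|^2 .
\end{equation}

\begin{lem}\label{lem:inv}
If $0\ne h\in E_1\otimes\C$ has type $(1,1)$ and weight $\sigma$ with $|\sigma|<3/8$, then $Q_1(h)>0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:div}, $\df h=0$. After complex conjugation we may assume $\sigma\ge0$. Then $a+b=1/2$ and $1/16<a\le b$. The top-degree form $\Xi=\pa\bp\eta$ is nonzero by \eqref{eq:ddbar}. Define
\[
t'=\frac{\re(L_Z\alpha,\alpha)}{\|\alpha\|^2},\qquad t''=\frac{\re(L_{\bar Z}\alpha,\alpha)}{\|\alpha\|^2}=t'+\sigma .
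\]
These numbers are the same for $\alpha=\eta,\bp\eta,\Xi$. Indeed, $L_Z$ and $L_{\bar Z}$ commute with $\pa$ and $\bp$, while $\bp^*\bp\eta=b\eta$ and $\pa^*\Xi=a\bp\eta$. Using $\bp^*\eta=0$, we compute
\[
\int w|\bp\eta|^2=\big(\bp(w\eta)-\bp f\wedge\eta,\,\bp\eta\big)=b\int w|\eta|^2-(\eta,L_{\bar Z}\eta).
\]
Together with the same computation for $\pa$ applied to $\bp\eta$, this gives
\[
[w]_\eta=[w]_\Xi+\frac{t'}a+\frac{t''}b .
\]
Put $Y=[|\na f|^2]_\Xi$. Since $\Xi$ has top degree and $\Delta f=|\na f|^2-w$,
\[
t'+t''=\frac12[w]_\Xi+[\Delta f]_\Xi=Y-\frac12[w]_\Xi .
\]
Also $(L_Z\Xi,\Xi)=(\iota_Z\Xi,\pa^*\Xi)$ and $|Z|^2=\frac12|\na f|^2$, so $t'^2\le aY/2$. Combining these relations, and using $\sigma\ge0$ and $2\le1/b\le4\le1/a$, we obtain
\begin{align*}
[w]_\eta&=2Y+t'\Big(\frac1a+\frac1b-4\Big)+\sigma\Big(\frac1b-2\Big)\\
&\ge\frac{4t'^2-|t'|}a\ge-\frac1{16a}>-1 .
\end{align*}
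This is the required inequality.
\end{proof}

\begin{prop}\label{prop:kahler}
If no weight has absolute value in $[3/8,1/2]$, then $N$ is $Q$-positive.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:anti} with $\nu=1/2$. The first alternative is excluded by hypothesis, and the second by $\Sc>0$. So $E_1\otimes\C$ has no component of type $(0,2)$, nor, by conjugation, of type $(2,0)$. A component of type $(1,1)$ has $|\sigma|\le1/2$ by \eqref{eq:ab}. Hence $|\sigma|<3/8$, and Lemma \ref{lem:inv} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}(iii)]
K\"ahler--Ricci shrinker surfaces are classified; see \cite{TZ00,WZ04} for the compact case and \cite{BCCD24,LW23} for the non-compact case. The K\"ahler--Einstein surfaces, $\C^2$ and $\CP^1\times\C$ are covered by case (i) and Lemma \ref{lem:prod}. There remain the Koiso--Cao \cite{Ko90,Cao96}, Wang--Zhu \cite{WZ04}, FIK \cite{FIK03} and BCCD \cite{BCCD24} shrinkers, all of which are toric.

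We use the standard toric description \cite{WZ04,Ci22}. The moment map $(x_1,x_2)$ pushes $\mathrm dV_g$ to a multiple of Lebesgue measure on the anticanonical polygon $P$, and each $J\na x_j$ has period $4\pi$. Moreover, $w=\la\xi,x\ra$, where $\xi$ is the unique critical point of $\int_Pe^{-\la\xi,x\ra}\mathrm dx$.

Each polygon below has a reflection symmetry, which forces $w=cy$ for the indicated linear function $y$. In particular, all weights lie in $\frac c2\Z$. If $\varrho$ denotes the density of $y$, then $c$ is the unique zero of the decreasing function $I(c)=\int y\varrho(y)e^{-cy}\mathrm dy$.
\[
\begin{array}{l|l|l|l}
 & P & y & \varrho\\ \hline
\text{Koiso--Cao}& x_1,x_2\ge-1,\ |x_1+x_2|\le1 & x_1+x_2\in[-1,1] & 2+y\\
\text{Wang--Zhu}& |x_1|,|x_2|\le1,\ x_1+x_2\ge-1 & x_1+x_2\in[-1,2] & 2-|y|\\
\text{FIK}& x_1,x_2\ge-1,\ x_1+x_2\ge-1 & x_1+x_2\ge-1 & 2+y\\
\text{BCCD}& x_1\ge-1,\ |x_2|\le1,\ x_1+x_2\ge-1 & 2x_1+x_2\ge-2 & \min\{2+y,1\}
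\end{array}
\]
In the first two cases $I(0)>0$. For Koiso--Cao, $I(c)=2\int_0^1(y^2\cosh cy-2y\sinh cy)\,\mathrm dy$ is negative at $c=3/5$, since $\cosh(3/5)<6/5$. Thus
\begin{equation}\label{eq:cKC}
0<c<3/5 .
\end{equation}
For Wang--Zhu,
\[
I(1)\le-2\int_0^1y^2(2-y)\,\mathrm dy+\int_1^2y(2-y)\,\mathrm dy=-\frac56+\frac23<0,
\]
so $0<c<1$. In both cases $w\ge-c>-1$, and case (i) applies.

For FIK, direct integration gives $c=\sqrt2$. For BCCD, $\int\varrho e^{-cy}\mathrm dy=(e^{2c}-e^c)/c^2$. Its logarithmic derivative $2+(e^c-1)^{-1}-2/c$ is negative at $1/2$ and positive at $3/4$, so $1/2<c<3/4$. In both cases $\frac c2\Z$ misses $[3/8,1/2]$, and Proposition \ref{prop:kahler} applies.
\end{proof}

\section{Rigidity of the Koiso--Cao shrinker}

In this section $N=\CP^2\#\overline{\CP^2}$ carries the Koiso--Cao metric. With $y\in[-1,1]$ and $x=2+y$, it has the form
\[
g=\Theta^{-1}\mathrm dy^2+\Theta\,\vartheta^2+x\,g_{S^2},\qquad f=2+cy .
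\]
Here $g_{S^2}$ is the unit round metric, and $\vartheta$ is the Hopf connection form whose differential is the area form. The function $\Theta=\Theta(y)$ is positive in the interior, and
\begin{equation}\label{eq:Theta}
\Theta'+\Big(\frac1x-c\Big)\Theta=-y,\qquad\Theta(\pm1)=0 .
\end{equation}

\begin{lem}\label{lem:Theta}
We have $\Theta\le\frac x2(1-y^2)\le\frac32$ and $\Sc>1$.
\end{lem}

\begin{proof}
Let $G=xe^{-cy}\big(\frac x2(1-y^2)-\Theta\big)$. By \eqref{eq:Theta},
\[
G'=xe^{-cy}(1+y)\Big[(1-y)\Big(1-\frac{cx}2\Big)-y\Big].
\]
By \eqref{eq:cKC}, the bracket is decreasing on $[-1,1]$ and changes sign. Since $G(\pm1)=0$, we conclude that $G\ge0$. Consequently,
\[
\Sc=f-|\na f|^2=2+cy-c^2\Theta\ge2-\frac35|y|-\frac{27}{50}(1-y^2)>1 . \qedhere
\]
\end{proof}

\begin{lem}\label{lem:spec}
The number $1$ is not an eigenvalue of $\mathcal A=-\Delta-\na_{\na f}$ on functions.
\end{lem}

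\begin{proof}
Decompose functions according to their $SU(2)$-spin $j\in\{0,\frac12,1,\dots\}$ and their Hopf charge $q\in\{-j,-j+1,\dots,j\}$. With $\rho=xe^{cy}$, the operator acts on the radial coefficient by
\[
\mathcal A_0+V_{j,q},\qquad\mathcal A_0\psi=-\frac{(\rho\Theta\psi')'}\rho,\qquad V_{j,q}=\frac{q^2}\Theta+\frac{j(j+1)-q^2}x .
\]
By \eqref{eq:Theta}, $(\rho\Theta)'/\rho=-y+2c\Theta$.

Suppose $j=0$, and let $\psi$ be a nonconstant eigenfunction with eigenvalue $\lambda$. Differentiating its equation and using \eqref{eq:Theta}, we see that $v=e^{cy}\psi'$ satisfies
\[
\lambda v=-\Theta v''-(\Theta'-y)v'+\Big(1+\frac{c\Theta}x\Big)v .
\]
Multiply by $xe^{-cy}\Theta v$ and integrate. Since $(xe^{-cy}\Theta^2)'=xe^{-cy}\Theta(\Theta'-y)$, the derivative terms contribute a nonnegative amount. Hence $\lambda>1$.

Suppose $j=1$ and $q=0$, so that $V_{j,q}=2/x$. The constant test function has Rayleigh quotient $\int2e^{cy}\mathrm dy/\int(2+y)e^{cy}\mathrm dy<1$, so the lowest eigenvalue is less than $1$. By min--max, every other eigenvalue exceeds the first nonzero eigenvalue of $\mathcal A_0$, and hence exceeds $1$.

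If $j=|q|=1$, then Lemma \ref{lem:Theta} gives $V_{j,q}\ge\frac23+\frac13$, with strict inequality for $y<1$. If $j\ge3/2$, it gives $V_{j,q}\ge j(j+1)/3>1$. All eigenvalues exceed $1$ in these cases.

Finally let $j=|q|=1/2$. Here $\psi$ vanishes at both endpoints. Put $W=-y/2-c\Theta/4$. From $\Theta\psi'^2\ge2W\psi\psi'-W^2\psi^2/\Theta$ and integration by parts, the lowest eigenvalue is at least the mean, with respect to $\psi^2\rho\,\mathrm dy$, of
\[
V_{j,q}-\frac{(\rho W)'}\rho-\frac{W^2}\Theta=\frac12+\frac{1+y}{2x}+\frac{1-y^2}{4\Theta}+\frac7{16}c^2\Theta .
\]
By Lemma \ref{lem:Theta}, this expression is at least $1+\frac7{16}c^2\Theta$. The eigenvalues again exceed $1$.
\end{proof}

\begin{thm}\label{thm:KC}
On the Koiso--Cao shrinker, $\ker\LL\cap\ker\df=0$. In particular, it is rigid.
\end{thm}

\begin{proof}
A compact shrinker with $\ker\LL\cap\ker\df=0$ is rigid by \cite{PS15} and \cite[Section 2]{LZ23}. Let $h$ lie in the complexification of this space and have weight $\sigma$. Let $\beta$ be its $(0,2)$-part, and let $\eta$ be the form associated with its $(1,1)$-part. Each type component of $h$ lies in $\ker\LL$, and \eqref{eq:ab} holds with $a+b=1$ if $\eta\ne0$.

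We first show that each type component is divergence-free. The $(0,1)$-form $v=\df\beta$ is a constant multiple of $\pa^*\eta$, because $\df h=0$. Suppose $v\ne0$. Then $a>0$, $\Box'v=av$ and $\Box''v=bv$. For a $(0,k)$-form $\alpha$, the Bochner formula and \eqref{eq:sol} give
\begin{equation}\label{eq:BK}
(\Box''\alpha,\alpha)=\|\na^{0,1}\alpha\|^2+\frac k2\|\alpha\|^2 .
\end{equation}
Thus $b\ge1/2$. Since $b<1$, applying \eqref{eq:BK} to $\bp v$ shows that $\bp v=0$. Hence $\bp^*v\ne0$, and $\pa\bp^*v$ is a nonzero $(1,0)$-form on which $\Box'$ acts by $a$. The conjugate of \eqref{eq:BK} gives $a\ge1/2$. So $a=b=1/2$ and $\na^{0,1}v=0$, whence $\|v\|^2=-(\beta,\na^{0,1}v)=0$. This contradiction shows that $\df\beta=0$. By conjugation the $(2,0)$-part is also divergence-free, and then so is the $(1,1)$-part.

Since $\Sc>1$, the second alternative of Lemma \ref{lem:anti} cannot occur for $\nu=0$. Thus $\beta$ is a weighted harmonic representative of a class in $H^1(N,T^{1,0}N)$. This group vanishes for the blow-up of $\CP^2$ at one point, so $\beta=0$. The $(2,0)$-part vanishes in the same way.

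Suppose $\eta\ne0$. If $ab=0$, then $\eta$ is the weighted harmonic representative of a Dolbeault class or of its conjugate. The flow of $J\na f$ acts trivially on cohomology, so $\sigma=0$. Then $a=b=0$, contrary to $a+b=1$. Hence $ab\ne0$, and by \eqref{eq:ddbar} we can write $\pa\bp\eta=\psi e^f\mathrm dV_g$ with $\psi\ne0$. On forms of top degree,
\[
(\Box'+\Box'')(\psi e^f\mathrm dV_g)=(\mathcal A\psi)e^f\mathrm dV_g .
\]
Therefore $\mathcal A\psi=\psi$, contradicting Lemma \ref{lem:spec}. We conclude that $h=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
Both surfaces are $Q$-positive by Theorem \ref{thm:classes}(iii). The Koiso--Cao shrinker is rigid by Theorem \ref{thm:KC}, and the FIK shrinker is rigid by \cite[Corollary 6.14]{LYZ26}. The conclusion follows from Theorem \ref{thm:main}.
\end{proof}

\section{Further discussion}

One would like Theorem \ref{thm:main} to hold for every shrinker $N$, or at least for every compact one. The following example shows that this cannot be achieved by verifying Definition \ref{def:Q}.

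\begin{exmp}\label{ex:indef}
Let $N$ be the Koiso--Cao shrinker on $\mathbb P(\mathcal O\oplus\mathcal O(5))\to\CP^5$ \cite{Ko90,Cao96}, so that $n=12$. We show that $Q_2$ is indefinite on $E_2$.

Here $w=cy$, where the moment coordinate $y\in[-1,1]$ has density $(6+5y)^5$. The identity $\int w=0$ forces $5\log\frac{6+5y}{6-5y}-2cy$ to change sign on $(0,1)$. By convexity, $25/3<2c<5\log11$, and in particular $4<c<6$. Put $t=c(6+5y)/5$, which ranges over $[t_0,t_1]=[c/5,11c/5]$. The weighted measure pushes forward to a multiple of $\rho\,\mathrm dt$ with $\rho=t^5e^{-t}$, and
\[
\rho(t_1)/\rho(t_0)=11^5e^{-2c}>1 .
\]

The K\"ahler form is $\mathrm d(t\vartheta)$ for a suitably normalized connection form $\vartheta$. For a smooth function $\phi(t)$, the closed $(1,1)$-form $\eta=\mathrm d(\phi\vartheta)$ extends smoothly to $N$ and has $|\eta|^2=\phi'^2+5\phi^2/t^2$. It is weighted harmonic exactly when $(\rho\phi')'=5\rho\phi/t^2$, and the associated symmetric tensor $h$ then lies in $E_2$ by \cite{HaMu11}. One solution is $\phi=1/\rho$, for which $|\eta|^2\rho=\phi''$. Up to a positive factor, $Q_2(h)$ equals
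\[
\big[(w+2)\phi'-\phi\big]_{t_0}^{t_1}<(c+1)\phi(t_1)+\Big(1-(c-2)\Big(\frac{25}c-1\Big)\Big)\phi(t_0)<\Big(7-\frac{15}2\Big)\phi(t_0)<0 .
\]

On the other hand, let $m_k$ be the $k$-th moment of $w$ for the normalized measure, and let $b_0<b_1$ be the values of $t\rho/\int\rho\,\mathrm dt$ at $t_0$ and $t_1$. Integrating $(t\rho w^k)'$ for $k=0,1,2$ gives
\[
m_2=6-(b_1-b_0)-c(b_0+b_1)<6,\qquad m_3=2m_2-(b_1-b_0)(c^2-m_2).
\]
Since $m_2\le c^2$, we have $m_3<12$. Lemma \ref{lem:ric} now gives $Q_2(\Rc)>0$.
\end{exmp}

For such a factor, the proof of Proposition \ref{prop:key} only places the limiting Hessian in the null cone of $Q_1$ on $N\times\R^d$. Ruling it out, or constructing shrinkers that do not split, would require information beyond Proposition \ref{prop:id}. We leave this question open.

\begin{thebibliography}{BCCD24}
\small

\bibitem[BCCD24]{BCCD24} R. H. Bamler, C. Cifarelli, R. J. Conlon and A. Deruelle, \emph{A new complete two-dimensional shrinking gradient K\"ahler--Ricci soliton}, Geom. Funct. Anal. 34 (2024).

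\bibitem[BL26]{BL26} R. H. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, arXiv:2611.29246.

\bibitem[Cao96]{Cao96} H.-D. Cao, \emph{Existence of gradient K\"ahler--Ricci solitons}, in Elliptic and Parabolic Methods in Geometry, A K Peters, 1996.

\bibitem[CZ10]{CZ10} H.-D. Cao and D. Zhou, \emph{On complete gradient shrinking Ricci solitons}, J. Differential Geom. 85 (2010).

\bibitem[Ch09]{Ch09} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem[ChZ17]{ChZ17} X. Cheng and D. Zhou, \emph{Eigenvalues of the drifted Laplacian on complete metric measure spaces}, Commun. Contemp. Math. 19 (2017).

\bibitem[Ci22]{Ci22} C. Cifarelli, \emph{Uniqueness of shrinking gradient K\"ahler--Ricci solitons on non-compact toric manifolds}, J. Lond. Math. Soc. 106 (2022).

\bibitem[CM25]{CM25} T. H. Colding and W. P. Minicozzi II, \emph{Singularities of Ricci flow and diffeomorphisms}, Publ. Math. IH\'ES (2025); arXiv:2109.06240.

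\bibitem[FL26]{FL26} H. Fang and Y. Li, \emph{On the rigidity of generalized cylinders}, arXiv:2611.33641.

\bibitem[FIK03]{FIK03} M. Feldman, T. Ilmanen and D. Knopf, \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler--Ricci solitons}, J. Differential Geom. 65 (2003).

\bibitem[HaMu11]{HaMu11} S. J. Hall and T. Murphy, \emph{On the linear stability of K\"ahler--Ricci solitons}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem[HM11]{HM11} R. Haslhofer and R. M\"uller, \emph{A compactness theorem for complete Ricci shrinkers}, Geom. Funct. Anal. 21 (2011).

\bibitem[KO26]{KO26} D. Kim and T. Ozuch, \emph{Blowdowns along Ricci flow in dimension four}, arXiv:2611.00139.

\bibitem[Ko90]{Ko90} N. Koiso, \emph{On rotationally symmetric Hamilton's equation for K\"ahler--Einstein metrics}, Adv. Stud. Pure Math. 18-I (1990).

\bibitem[LZZ24]{LZZ24} C. Li, H. Zhang and X. Zhang, \emph{Rigidity of eigenvalues of shrinking Ricci solitons}, arXiv:2405.10495.

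\bibitem[LLW21]{LLW21} H. Li, Y. Li and B. Wang, \emph{On the structure of Ricci shrinkers}, J. Funct. Anal. 280 (2021).

\bibitem[Li26]{Li26} Y. Li, \emph{Strong uniqueness of generalized cylindrical tangent flows}, arXiv:2611.41106.

\bibitem[LW20]{LW20} Y. Li and B. Wang, \emph{Heat kernel on Ricci shrinkers}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem[LW23]{LW23} Y. Li and B. Wang, \emph{On K\"ahler Ricci shrinker surfaces}, arXiv:2301.09784.

\bibitem[LW24]{LW24} Y. Li and B. Wang, \emph{Rigidity of the round cylinders in Ricci shrinkers}, J. Differential Geom. 127 (2024).

\bibitem[LYZ26]{LYZ26} Y. Li, L. Yan and W. Zhang, \emph{On the geometry of asymptotically conical Ricci shrinkers (I): weighted analysis}, arXiv:2610.39814.

\bibitem[LZ23]{LZ23} Y. Li and W. Zhang, \emph{On the rigidity of Ricci shrinkers}, arXiv:2305.06143.

\bibitem[NO25a]{NO25a} K. Naff and T. Ozuch, \emph{Linear stability of the blowdown Ricci shrinker in 4D}, arXiv:2509.05470.

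\bibitem[NO25b]{NO25b} K. Naff and T. Ozuch, \emph{Linear stability and instability of K\"ahler Ricci solitons}, arXiv:2511.15885.

\bibitem[PS15]{PS15} F. Podest\`a and A. Spiro, \emph{On moduli spaces of Ricci solitons}, J. Geom. Anal. 25 (2015).

\bibitem[TZ00]{TZ00} G. Tian and X. Zhu, \emph{Uniqueness of K\"ahler--Ricci solitons}, Acta Math. 184 (2000).

\bibitem[WZ04]{WZ04} X.-J. Wang and X. Zhu, \emph{K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. 188 (2004).

\bibitem[We64]{We64} A. Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. 80 (1964).

\bibitem[Yo12]{Yo12} T. Yokota, \emph{Perelman's reduced volume and a gap theorem for the Ricci flow}, Comm. Anal. Geom. 17 (2009); addendum, ibid.\ 20 (2012).

\end{thebibliography}

\end{document}
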